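\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\vt}{\vartheta}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\st}{\mathrm{s}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Fa}{\mc F^{\mathrm a}}
\newcommand{\Fwa}{\mc F^{\mathrm{wa}}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
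\DeclareMathOperator{\Gal}{Gal}

\title{Contractibility of $p$-adic period domains and retractions onto Bruhat-Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $p$-adic period domains, viewed as Berkovich spaces, are contractible. This holds for every non-empty weakly admissible locus, and for the admissible locus of every local Shimura datum, which Gleason and Louren\c co had shown to be connected. The contraction translates the flag variety by the Shilov points of a growing family of congruence subgroups attached to a point of the Bruhat-Tits building.

For basic data, we show that the stable part of the period domain retracts by an equivariant deformation onto the building, embedded as by R\'emy, Thuillier and Werner.

Finally, we give a necessary and sufficient condition, in terms of root data, for the whole period domain to retract equivariantly onto the building. Such a retraction had been constructed by Shen and Zhao for Grassmannians of coprime signature.
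\end{abstract}

\tableofcontents

\section*{Introduction}

The purpose of this article is to determine the homotopy type of $p$-adic period domains and to relate it to Bruhat-Tits buildings. Period domains are open subsets of $p$-adic flag varieties. They were introduced by Rapoport and Zink in \cite{RZ} as targets of period maps, and are studied at length in \cite{DOR}.

Recall that they are attached to a triple $(G,\mu,b)$. Here $G$ is a connected reductive group over $\QQ_p$, $\mu$ is a conjugacy class of geometric cocharacters with reflex field $E$, and $b\in G(\breve\QQ_p)$. Fix a complete extension $K$ of $\breve E$, and let $\mc F$ be the Berkovich space over $K$ of the flag variety of $(G,\mu)$. The \textit{weakly admissible locus} $\Fwa\subset \mc F$ is defined by a semistability condition on filtered isocrystals. If $\mu$ is minuscule and the class of $b$ lies in the Kottwitz set $B(G,\mu)$, the triple is called a \textit{local Shimura datum}. In that case $\Fwa$ contains the \textit{admissible locus} $\Fa$, which is the image of the period map of the local Shimura variety. Both loci are open and stable under $J(\QQ_p)$, where $J$ is the $\sigma$-centraliser of $b$. The inclusion $\Fa\subset\Fwa$ is usually strict \cite{CFS}.

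The basic example is Drinfeld's half-space. It contains the building of $\PGL_n$ and retracts onto it \cite{Ber90,Ber95}, and this picture underlies $p$-adic uniformisation. Much less is known about the topology of other period domains. Hartl conjectured that $\Fa$ is connected \cite[Conjecture 6.5]{Har}. In \cite{GL}, Gleason and Louren\c co prove this, and show that $\Fa$ is geometrically dense in $\mc F$. To our knowledge, the homotopy type of $\Fa$, and even its topological fundamental group, had not been determined in general.

Buildings enter as follows. Berkovich \cite{Ber90}, then R\'emy, Thuillier and Werner \cite{RTW}, map the building of a reductive group into its analytic flag varieties; Chanfi \cite{Cha} extends the construction to quasi-reductive groups. In \cite{SZ}, Shen and Zhao prove that, for a basic local Shimura datum, this map takes its values in the Hodge-Tate period domain. For $\GL_n$ and $\mu=(1^d,0^{n-d})$ with $d$ prime to $n$, they also construct a continuous retraction of the period domain onto the building. This leaves two problems: for which data is there such a retraction, and does it account for the homotopy type?

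Our first result holds for arbitrary $b$.

\begin{thmx}\label{thmA}
Let $(G,\mu,b)$ and $K$ be as above.
\begin{enumerate}
\item If $\Fwa$ is non-empty, it is contractible.
\item If $(G,\mu,b)$ is a local Shimura datum, then $\Fa$ is contractible.
\end{enumerate}
\end{thmx}

Assume now that $b$ is basic, so that $J$ is an inner form of $G$. Let $\mc B$ be the building of $J^{\ad}$ over $\QQ_p$ and $\vt:\mc B\to\mc F$ the map of \cite{RTW}. Choose a maximal split torus $S$ of $J^{\ad}$ and a maximal torus $T\supset S$. Let $W$ be the absolute Weyl group and $\omega_1,\dots,\omega_\ell\in X_*(S)_\QQ$ the relative fundamental coweights. Fix a rational inner product on $X_*(T)_\QQ$ invariant under $W$ and the Galois group, and view $\mu$ in $X_*(T)$. We say that $\mu$ is \textit{non-degenerate} if it is nontrivial on each isotropic $\QQ_p$-simple factor of $J^{\ad}$. The other factors act trivially on $\mc F$ and may be discarded.

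\begin{thmx}\label{thmB}
Assume that $b$ is basic and that $\mu$ is non-degenerate. Let $D$ be either $\Fwa$, assumed non-empty, or the admissible locus $\Fa$ of a local Shimura datum. Let $D^{\st}\subset D$ be the dense open subset of stable points\footnote{See Definition \ref{def:stable}.}.
\begin{enumerate}
\item The map $\vt$ is a closed embedding of $\mc B$ in $D^{\st}$, and there is a $J(\QQ_p)$-equivariant strong deformation retraction of $D^{\st}$ onto $\vt(\mc B)$.
\item The following are equivalent:
\begin{enumerate}
\item We have $(w\mu,\omega_i)\ne0$ for all $w\in W$ and $1\le i\le \ell$.
\item We have $D=D^{\st}$.
\item There is a $J(\QQ_p)$-equivariant strong deformation retraction of $D$ onto $\vt(\mc B)$.
\item There is a $J(\QQ_p)$-equivariant map, continuous or not, from $D$ to $\mc B$.
\end{enumerate}
\end{enumerate}
\end{thmx}

The Hodge-Tate period domain of a basic local Shimura datum is the admissible locus of the dual datum \cite[\S5.1]{CFS}, so the setting of \cite{SZ} is covered. Groups over finite extensions of $\QQ_p$ are covered by restriction of scalars. When $J^{\ad}$ is split and simple and $\mu$ is minuscule, condition (a) singles out exactly the Grassmannians of \cite{SZ}. It also holds for suitable inner forms and Weil restrictions, and for every group when $\mu$ is sufficiently general (Section \ref{sect:examples}).

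Our method is the one used in \cite{RTW} and \cite{Cha} to compactify buildings. A point $x$ of the building is replaced by the Shilov point of its analytic stabiliser. This point is pushed to the flag variety and computed, on each apartment, as a monomial norm on a big cell. We apply this to all congruence subgroups of the stabiliser, indexed by a radius $t\in[0,1]$, and let the resulting points $\vt_t(x)$ act on an arbitrary point $z$ of the flag variety. This gives a path $h(x,t,z)$ from $z$ to $\vt(x)$. The points $\vt_t(x)$ belong to the analytic filtrations studied by Mayeux \cite{May}. The idea of contracting a space by translating it along a growing family of affinoid groups is due to Berkovich \cite[\S6.1]{Ber90}.

The first difficulty is to keep these paths inside $\Fa$, whose complement is in general not a union of subvarieties. We observe that, for $t>0$, the point $h(x,t,z)$ acquires a whole open polydisc of preimages after an extension of scalars. It therefore lies in every subset that is dense after all extensions of scalars. The density theorem of \cite{GL} then gives Theorem \ref{thmA}.

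The second difficulty is equivariance, which requires choosing $x$ as a continuous function of $z$. We attach to $z$ a convex function on the building, of Kempf-Ness type; non-archimedean functions of this kind go back to Burnol \cite{Bur}. Van der Put and Voskuil \cite{PV,Vos} had already attached convex subsets of the building to semistable points, and the related question of cocompactness is studied in \cite{Mie,Shr}. Minimising sets behave badly under perturbation, so we use the circumcentre of a sublevel set. A computation on apartments shows that this recovers $x$ from $\vt(x)$.

The last point is the converse in Theorem \ref{thmB}. When (a) fails, we use a Levi subgroup to produce a point of $D$ fixed by a hyperbolic isometry of $\mc B$.

All statements concern the topological spaces underlying Berkovich spaces. We do not treat the non-minuscule analogues of $\Fa$ inside the $B_{\mathrm{dR}}^+$-Grassmannian, which are also considered in \cite{GL}.

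\subsection*{Structure of the article}

Section \ref{sect:homotopy} constructs the map $h$. Section \ref{sect:dense} uses it to contract dense subsets of flag varieties. Section \ref{sect:retraction} constructs the retraction and identifies the obstruction to extending it. These three sections are valid over any local field and use no $p$-adic Hodge theory. Section \ref{sect:period} deduces Theorems \ref{thmA} and \ref{thmB} and gives examples.

\subsection*{Notations and preliminaries}

In Sections \ref{sect:homotopy} to \ref{sect:retraction}, $k$ is a non-archimedean local field, $K$ is a complete valued extension of $k$, and $G$ is a connected semisimple $k$-group.

\subsubsection*{Analytic spaces}
\begin{itemize}
\item A \textit{large field} is a complete algebraically closed extension $\Omega$ of $K$ with $|\Omega^\times|=\RR_{>0}$. Its valuation ring is $\Omega^\circ$. Any two complete extensions of a complete field $K'\supset K$ embed over $K'$ in a common large field.
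\item Let $Y$ be a $K$-variety. Each point of $Y^{\an}$ is represented by an element of $Y(\Omega)$ for some large $\Omega$. Two representatives define the same point exactly when they become equal in a common large extension.
\item The projection $\pr_\Omega:Y_\Omega^{\an}\to Y^{\an}$ is continuous and surjective. If $Y$ is projective, both spaces are compact Hausdorff.
\item If $Y$ is integral, a point of $Y^{\an}$ is \textit{Zariski-generic} if it lies above the generic point of $Y$.
\end{itemize}

\subsubsection*{Flag varieties}
\begin{itemize}
\item We fix a \textit{flag variety} $X$ of $G_K$, that is, a projective $G_K$-variety that becomes isomorphic to $G/P$ over an algebraic closure, for a parabolic subgroup $P$.
\item We fix a very ample $G_K$-linearised line bundle $L$ on $X$, and set $V=H^0(X,L)^*$. Thus $X$ is a variety of lines in $V$. A vector $v\in V(\Omega)$ \textit{lies above} $z\in X^{\an}$ if it spans a line representing $z$.
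\item Let $T$ be a maximal torus of $G_\Omega$, with Weyl group $W$. The weights of the $T$-fixed lines belonging to $X$ form a single orbit $W\chi$, and all weights of $V$ lie in its convex hull \cite[II.2.2]{Jan}. We write $v_\psi$ for the component of weight $\psi$ of a vector $v$.
\end{itemize}

\subsubsection*{Buildings and Bruhat-Tits theory}
We use the following facts, for which we refer to \cite{BT1}, \cite{BT2} and \cite[\S1.3]{RTW}.
\begin{itemize}
\item The building $\mc B=\mc B(G,k)$ is a locally finite complete CAT(0) complex. The apartment $A(S)$ of a maximal split torus $S$ is an affine space under $X_*(S)_\RR$. Any two points lie in an apartment. The stabiliser $G(k)_x$ of a point is compact and acts transitively on the apartments containing $x$.
\item Let $\Omega$ be large. Then $G(\Omega)$ acts transitively on $\mc B(G,\Omega)$. An element $\tau\in T(\Omega)$ translates the apartment $A(T)$ by the vector $u$ such that $|\psi(\tau)|=e^{\langle\psi,u\rangle}$ for all $\psi\in X^*(T)$. Every $u\in X_*(T)_\RR$ occurs in this way.
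\item The stabiliser of $x\in\mc B(G,\Omega)$ is $\mc G_x(\Omega^\circ)$, for a Chevalley model $\mc G_x$ of $G_\Omega$. If $x\in A(T)$, then $T$ extends to a split maximal torus of $\mc G_x$. The formation of $\mc G_x$ commutes with conjugation and with extensions of $\Omega$. The group $\mc G_x(\Omega^\circ)$ acts transitively on $X(\Omega)$.
\item There are $G(k)$-equivariant injections $\mc B\to\mc B(G,\Omega)$, compatible with isometric $k$-embeddings of large fields. They map each $A(S)$ affinely into some $A(T)$ with $S_\Omega\subset T$, with linear part the inclusion $X_*(S)_\RR\subset X_*(T)_\RR$. See \cite{Rou} and \cite[\S1.3.4]{RTW}, and also \cite[\S1]{Cha} for finite extensions. We treat these injections as inclusions.
\end{itemize}

\section{Congruence subgroups and their action on flag varieties}\label{sect:homotopy}

In this section, we construct a continuous map
$$h:\mc B\times[0,1]\times X^{\an}\longrightarrow X^{\an}$$
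that interpolates between the identity of $X^{\an}$ and the map from the building to $X^{\an}$.

\subsection{An explicit formula on the big cell}

Let $\Omega$ be a large field.

\begin{defn}
For $x\in\mc B(G,\Omega)$ and $t\in[0,1]$, let $G_{x,t}(\Omega)$ be the group of elements of $\mc G_x(\Omega^\circ)$ that are congruent to $1$ modulo the ideal $\{a\in\Omega^\circ:|a|\le t\}$.
\end{defn}

Thus $G_{x,0}(\Omega)$ is trivial, $G_{x,1}(\Omega)$ is the stabiliser of $x$, and $gG_{x,t}(\Omega)g^{-1}=G_{gx,t}(\Omega)$ for $g\in G(\Omega)$.

Fix an apartment $A(T)$, a point $o\in A(T)$, a system of positive roots, and an ordering of the roots. The big cell
$$\mc C=\prod_{\alpha<0}\mc U_\alpha\times\mc T\times\prod_{\alpha>0}\mc U_\alpha$$
is an open subscheme of $\mc G_o$. It has coordinates $\xi_\alpha$ on the root groups and $s_1,\dots,s_n$ on $\mc T$, where the $s_i$ form a basis of $X^*(T)$. Set $\eta_i=s_i-1$. For $f\in\Omega[G]$, there is a monomial $s^m$ such that, on the big cell,
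$$s^mf=\sum_{\nu,\kappa}f_{\nu,\kappa}\,\xi^\nu\eta^\kappa$$
is a polynomial. The case $t=1$ of the next statement is the formula of \cite[Proposition 2.6]{RTW} and \cite[\S2.3]{Cha}.

\begin{prop}\label{prop:formula}
For $x\in A(T)$ and $t\in[0,1]$, we have, with the convention $0^0=1$,
\begin{equation}\label{eq:formula}
\sup_{g\in G_{x,t}(\Omega)}|f(g)|=\max_{\nu,\kappa}\ |f_{\nu,\kappa}|\;t^{|\nu|+|\kappa|}\prod_\alpha e^{\nu_\alpha\langle\alpha,x-o\rangle}.
\end{equation}
\end{prop}

\begin{proof}
Choose $\tau\in T(\Omega)$ with $\tau o=x$. Conjugation by $\tau$ maps $G_{o,t}(\Omega)$ onto $G_{x,t}(\Omega)$, fixes the $s_i$, and multiplies $\xi_\alpha$ by $\alpha(\tau)$. We may therefore assume that $x=o$.

\textit{Step 1: $t<1$.} Elements of $G_{o,t}(\Omega)$ reduce to the identity over the residue field, so they lie in $\mc C(\Omega^\circ)$. Hence $G_{o,t}(\Omega)$ is the polydisc $|\xi_\alpha|\le t$, $|\eta_i|\le t$, on which $|s^m|=1$. Because $\Omega$ is large, the supremum of a polynomial on this polydisc is its Gauss norm of radius $t$.

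\textit{Step 2: $t=1$.} The right-hand side is the Gauss norm of $s^mf$ in the variables $(\xi,\eta)$, which equals its Gauss norm in the variables $(\xi,s)$. It is thus the supremum of $|f|$ on $\mc C(\Omega^\circ)$. The $\Omega^\circ$-module $\Omega^\circ[\mc G_o]$ is free, since it comes by base change from a subring of a Laurent polynomial ring over $\ZZ$. If $f\neq0$, we may therefore scale $f$ so that it lies in $\Omega^\circ[\mc G_o]$ and has nonzero reduction. Then $|f|\le1$ on $\mc G_o(\Omega^\circ)$. The special fibre of $\mc G_o$ is integral, so the reduction of $f$ does not vanish identically on the big cell. Both sides are thus equal to $1$.
\end{proof}

The right-hand side of \eqref{eq:formula} defines a multiplicative seminorm on the ring of the big cell. We denote by $\vt_t(x)\in G_\Omega^{\an}$ the corresponding point. The left-hand side shows that it depends only on $x$ and $t$, that it is invariant under left and right translation by $G_{x,t}(\Omega)$, and that $\vt_t(gx)=g\vt_t(x)g^{-1}$. The right-hand side gives the following.

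\begin{cor}\label{cor:basechange}
If $\Omega\subset\Omega'$ are large and $f\in\Omega[G]$, then $|f|$ has the same supremum on $G_{x,t}(\Omega)$ and on $G_{x,t}(\Omega')$.
\end{cor}

\subsection{Translating the flag variety}

Let $x\in\mc B$, $t\in[0,1]$ and $z\in X^{\an}$. Choose a representative $\tilde z\in X(\Omega)$ of $z$. We define $h(x,t,z)$ as the image of $\vt_t(x)$ under
$$G_\Omega^{\an}\xrightarrow{\ g\mapsto g\tilde z\ }X_\Omega^{\an}\xrightarrow{\ \pr_\Omega\ }X^{\an}.$$
Equivalently, if $v$ spans the line $\tilde z$, then $h(x,t,z)$ is the image in $X^{\an}$ of the point of $(V\setminus\{0\})^{\an}$ given by the seminorm
\begin{equation}\label{eq:h}
f\longmapsto\sup_{g\in G_{x,t}(\Omega)}|f(gv)|,\qquad f\in K[V].
\end{equation}
By Corollary \ref{cor:basechange}, the result does not change when $\Omega$ is enlarged, so it does not depend on $\tilde z$. For the same reason, $h$ commutes with the projections $\pr_\Omega$.

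\begin{prop}\label{prop:h}
The map $h$ has the following properties.
\begin{enumerate}
\item It is continuous, and $h(\gamma x,t,\gamma z)=\gamma h(x,t,z)$ for $\gamma\in G(k)$.
\item We have $h(x,0,z)=z$.
\item The point $\vt_X(x):=h(x,1,z)$ does not depend on $z$.
\item We have $h(x,t,\vt_X(x))=\vt_X(x)$ for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
\begin{enumerate}
\item Equivariance follows from \eqref{eq:h}. As $\mc B$ is locally finite, it suffices to prove continuity for $x$ in a closed chamber $C$. For $\Omega$ large, the map
$$C\times[0,1]\times X_\Omega^{\an}\to C\times[0,1]\times X^{\an}$$
is a continuous surjection of compact Hausdorff spaces, hence a quotient map. We may thus assume that $K$ is large, and that $C$ lies in an apartment $A(T)$ of $\mc B(G,K)$.

For $f\in K[V]$, there is a finite expansion
$$s^m(g)f(gv)=\sum_{\nu,\kappa}f_{\nu,\kappa}(v)\,\xi(g)^\nu\eta(g)^\kappa,\qquad f_{\nu,\kappa}\in K[V].$$
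By Proposition \ref{prop:formula}, the value of \eqref{eq:h} at $f$ is
$$\max_{\nu,\kappa}\ |f_{\nu,\kappa}(v)|\;t^{|\nu|+|\kappa|}\prod_\alpha e^{\nu_\alpha\langle\alpha,x-o\rangle}.$$
This is continuous in $(x,t,v)\in C\times[0,1]\times V^{\an}$. Locally on $X^{\an}$, we can choose $v$ continuously in $z$ by setting a coordinate equal to $1$. Continuity follows.

\item The group $G_{x,0}(\Omega)$ is trivial.

\item Two points of $X^{\an}$ have representatives over a common large field $\Omega$. These differ by an element of $G_{x,1}(\Omega)$, and $\vt_1(x)$ is invariant under right translation by this group.

\item Let $v\in V(\Omega)$ span a line of $X$, and let $g_0\in G(\Omega')$ represent $\vt_1(x)\in G_\Omega^{\an}$. Then $g_0v$ lies above $\vt_X(x)$. Moreover $g_0\in G_{x,1}(\Omega')$, since all elements of $\Omega^\circ[\mc G_x]$ are bounded by $1$ at $g_0$. For $f\in K[V]$, Corollary \ref{cor:basechange} yields
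$$|f(g_0v)|\le\sup_{g\in G_{x,t}(\Omega')}|f(gg_0v)|\le\sup_{g\in G_{x,1}(\Omega')}|f(gv)|=|f(g_0v)|.\qedhere$$
\end{enumerate}
\end{proof}

The point $\vt_1(x)$ is the Shilov point of the analytic stabiliser of $x$. Hence $\vt_X:\mc B\to X^{\an}$ is the map of \cite[\S2.4 and Appendix C]{RTW}. It is continuous and $G(k)$-equivariant.

\section{Contracting dense subsets}\label{sect:dense}

We now show that the paths $t\mapsto h(x,t,z)$ immediately enter any sufficiently dense subset of $X^{\an}$ and never leave it.

\begin{defn}
A subset $D\subset X^{\an}$ is \textit{universally dense} if $\pr_\Omega^{-1}(D)$ is dense in $X_\Omega^{\an}$ for every large field $\Omega$.
\end{defn}

\begin{lem}\label{lem:interior}
Let $x\in\mc B$, $z\in X^{\an}$ and $0<t\le1$. The point $h(x,t,z)$ is Zariski-generic. Moreover, there is a large field $\Omega'$ such that $\pr_{\Omega'}^{-1}(h(x,t,z))$ has non-empty interior.
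\end{lem}

\begin{proof}
We first identify $h(x,t,z)$ with the image of a Gauss point, then describe an open set in its fibre.

\textit{Step 1:} Let $\tilde z\in X(\Omega)$ represent $z$, and let $P$ be its stabiliser. Since $G_{x,1}(\Omega)$ is transitive on $X(\Omega)$, there is a maximal torus $T\subset P$ with $x\in A(T)$. Take $o=x$, and choose the positive roots among the roots of $P$. Let $\Psi$ be the set of roots that are not roots of $P$, and order the negative roots so that those in $\Psi$ come first.

The map $u\mapsto u\tilde z$ identifies $\prod_{\alpha\in\Psi}U_\alpha$ with an open subset $\mathbb A^\Psi_\Omega$ of $X_\Omega$. All other factors of the big cell lie in $P$. On the big cell, the orbit map of $\tilde z$ is therefore the projection to the coordinates $(\xi_\alpha)_{\alpha\in\Psi}$. By \eqref{eq:formula}, it sends $\vt_t(x)$ to the Gauss norm
$$\Big\|\sum_\nu f_\nu\xi^\nu\Big\|_t=\max_\nu|f_\nu|t^{|\nu|}.$$
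This is a norm, which proves the first assertion.

\textit{Step 2:} Let $a\in\mathbb A^\Psi(\Omega')$ represent this Gauss point, so that $|f(a)|=\|f\|_t$ for all $f\in\Omega[\xi]$. In particular $|a_\alpha|=t$. Let $a'$ be a point over an extension of $\Omega'$ with $|a'_\alpha-a_\alpha|<t$ for all $\alpha$. Then $|a'^\nu-a^\nu|<t^{|\nu|}$ for each $\nu$. For $f\ne0$ we get $|f(a')-f(a)|<\|f\|_t$, hence $|f(a')|=\|f\|_t$. The open polydisc $\{|\xi_\alpha-a_\alpha|<t\}$ of $X_{\Omega'}^{\an}$ thus lies in the fibre above $h(x,t,z)$.
\end{proof}

\begin{thm}\label{thm:contraction}
Let $D\subset X^{\an}$ be universally dense. Then $h(x,t,z)\in D$ for all $x\in\mc B$, $z\in X^{\an}$ and $t>0$. In particular, $D$ contains $\vt_X(\mc B)$, and for each $x\in\mc B$ the map $h(x,\cdot,\cdot)$ is a strong deformation retraction of $D$ onto the point $\vt_X(x)$.
\end{thm}

\begin{proof}
With $\Omega'$ as in Lemma \ref{lem:interior}, the dense set $\pr_{\Omega'}^{-1}(D)$ meets the fibre above $h(x,t,z)$. Hence $h(x,t,z)\in D$. The rest follows from Proposition \ref{prop:h}.
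\end{proof}

\begin{cor}\label{cor:generic}
A subset of $X^{\an}$ that contains all Zariski-generic points is universally dense, and therefore contractible.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:h} and Lemma \ref{lem:interior} over a large field $\Omega$. Each $z\in X_\Omega^{\an}$ is the limit as $t\to0$ of the Zariski-generic points $h(x,t,z)$. These project to Zariski-generic points of $X^{\an}$.
\end{proof}

\section{Retracting onto the building}\label{sect:retraction}

In this section, we let the point $x$ depend on $z$ in order to make the contraction equivariant. We assume throughout that $X$ is \textit{non-degenerate}, meaning that no isotropic $k$-simple factor of $G$ acts trivially on $X$.

\subsection{Convex functions on the building}

Fix a point $o\in\mc B$ and a $K$-basis of $V$, and let $|\cdot|$ be the maximum norm in that basis. For $\Omega$ large, $x\in\mc B(G,\Omega)$ and $v\in V(\Omega)$, set
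$$\|v\|_x=\sup\{|g^{-1}v| : g\in G(\Omega),\ go=x\}.$$
We have $\|gv\|_{gx}=\|v\|_x$ for $g\in G(\Omega)$.

\begin{lem}\label{lem:norm}
\begin{enumerate}
\item There are finitely many linear forms $l_j$ on $V_\Omega$ such that $\|v\|_x=\max_j|l_j(v)|$ for every large $\Omega'\supset\Omega$ and every $v\in V(\Omega')$. In particular, $\|\cdot\|_x$ is a norm, and it is compatible with extensions of $\Omega$.
\item If $x\in A(T)$ and $u\in X_*(T)_\RR$, then
\begin{equation}\label{eq:norm}
\|v\|_{x+u}=\max_\psi\|v_\psi\|_x\,e^{-\langle\psi,u\rangle}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Choose $g_1$ with $g_1o=x$. Then $\|v\|_x$ is the supremum on $G_{o,1}(\Omega)$ of the absolute values of the coordinates of $g\mapsto g^{-1}g_1^{-1}v$. These are regular functions on $G$, and their coefficients in \eqref{eq:formula} are linear forms in $v$. This proves 1.

The norm $\|\cdot\|_x$ is invariant under $T(\Omega^\circ)$. Distinct characters of $T$ are linearly independent on the points of $T$ over the residue field. Hence each projection $v\mapsto v_\psi$ is an $\Omega^\circ$-linear combination of elements of $T(\Omega^\circ)$, and $\|v\|_x=\max_\psi\|v_\psi\|_x$. Apply this to $\tau^{-1}v$, where $\tau\in T(\Omega)$ translates by $u$.
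\end{proof}

For $z\in X^{\an}$, choose a vector $v$ above $z$ and define
$$\phi_z:\mc B\to\RR,\qquad \phi_z(x)=\log\|v\|_x-\log\|v\|_o.$$
By Lemma \ref{lem:norm}, this function depends only on $z$.

\begin{prop}\label{prop:phi}
The functions $\phi_z$ are convex and uniformly Lipschitz. The map $z\mapsto\phi_z$ is continuous for the topology of uniform convergence on compact sets. For $\gamma\in G(k)$, the difference $\phi_{\gamma z}\circ\gamma-\phi_z$ is constant.
\end{prop}

\begin{proof}
By \eqref{eq:norm}, the restriction of $\phi_z$ to an apartment $A(S)$ is a maximum of affine functions whose linear parts are opposite to weights of $S$ in $V$. This gives the first assertion, because all apartments are conjugate and any two points lie in one of them. For fixed $x$, the function $z\mapsto\phi_z(x)$ is continuous on $X_\Omega^{\an}$ by Lemma \ref{lem:norm}. It is then continuous on the quotient $X^{\an}$, and the second assertion follows by equicontinuity. The last one follows from $\|\gamma v\|_{\gamma x}=\|v\|_x$.
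\end{proof}

\subsection{Stable points}

Let $\lambda$ be a cocharacter of $G$ defined over $k$, and let $v$ lie above $z$. Write $v=\sum_nv_n$ with $\lambda(a)v_n=a^nv_n$. The Hilbert-Mumford weight of $z$ is
$$m(z,\lambda)=\max\{-n: v_n\ne0\}.$$
It depends only on the point of the scheme $X$ below $z$.

\begin{defn}\label{def:stable}
The point $z$ is \textit{semistable} (resp. \textit{stable}) if $m(z,\lambda)\ge0$ (resp. $m(z,\lambda)>0$) for every nontrivial cocharacter $\lambda$ of $G$ defined over $k$. We denote by $X^{\sst}$ and $X^{\st}$ the corresponding subsets of $X^{\an}$.
\end{defn}

\begin{lem}\label{lem:proper}
A point $z$ is stable if and only if all sublevel sets of $\phi_z$ are bounded.
\end{lem}

\begin{proof}
By \eqref{eq:norm}, $\phi_z$ is bounded above on a ray of direction $u\ne0$ in $A(S)$ if and only if $\langle\psi,u\rangle\ge0$ for all $\psi$ with $v_\psi\ne0$. These inequalities define a rational polyhedral cone. It has a nonzero point if and only if $m(z,\lambda)\le0$ for some nontrivial $\lambda\in X_*(S)$. Thus $z$ is stable if and only if $\phi_z$ is unbounded above on every ray in every apartment. This holds if the sublevel sets are bounded.

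Conversely, suppose that a sublevel set $Z$ is unbounded. We may assume that it contains $o$. Fix $S$ with $o\in A(S)$, and choose points $\gamma_n(o+u_n)\in Z$ with $\gamma_n\in G(k)_o$ and $|u_n|\to\infty$. After extraction, $\gamma_n\to\gamma$ and $u_n/|u_n|\to u$. As $Z$ is closed and convex, it contains the ray $\gamma(o+\RR_{\ge0}u)$. Hence $z$ is not stable.
\end{proof}

We now compute $\phi_z$ when $z$ comes from the building. For $u\in X_*(T)_\RR$, set
$$N(u)=\max_{w\in W}\big(-\langle w\chi,u\rangle\big).$$

\begin{prop}\label{prop:cone}
Let $y\in A(S)\subset A(T)$ and $z=\vt_X(y)$. For $u\in X_*(S)_\RR$ and $\gamma\in G(k)_y$, we have
$$\phi_z(\gamma(y+u))=\phi_z(y)+N(u),$$
and $N(u)>0$ if $u\ne0$. Consequently, $\vt_X(y)$ is stable, and so is every Zariski-generic point.
\end{prop}

\begin{proof}
Since $\gamma$ fixes $y$ and $z$, Proposition \ref{prop:phi} allows us to assume $\gamma=1$. Let $v\in V(\Omega)$ span a line of $X$, and let $g_0\in G(\Omega')$ represent $\vt_1(y)$. Then $g_0v$ lies above $z$. For each weight $\psi$, the function $v'\mapsto\|v'_\psi\|_y$ is the maximum of the absolute values of finitely many $\Omega$-linear forms. Hence
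$$\|(g_0v)_\psi\|_y=\sup_{g\in G_{y,1}(\Omega)}\|(gv)_\psi\|_y\le\|v\|_y.$$
Equality holds for $\psi\in W\chi$, because some $g\in G_{y,1}(\Omega)$ maps $v$ into the $T$-fixed line of $X$ of weight $\psi$. All other weights lie in the convex hull of $W\chi$. The formula now follows from \eqref{eq:norm}.

The orbit $W\chi$ has sum zero. So $N(u)\ge0$, with equality only if $u$ is orthogonal to $W\chi$. As $L$ is ample, the span of $W\chi$ contains the roots of each geometric simple factor that acts nontrivially on $X$. A nonzero $u\in X_*(S)_\RR$ has a nonzero component in some isotropic $k$-simple factor. Being Galois-invariant, it has a nonzero component in each geometric simple factor of the latter. One of these acts nontrivially on $X$, so $N(u)>0$.

The sublevel sets of $\phi_z$ are therefore bounded, and $z$ is stable. It is Zariski-generic by Lemma \ref{lem:interior}, and stability depends only on the underlying point of the scheme $X$.
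\end{proof}

\subsection{Construction of the retraction}

Recall that a non-empty bounded subset $Z$ of a complete CAT(0) space lies in a unique closed ball of minimal radius \cite[II.2.7]{BH}. Its centre is the \textit{circumcentre} of $Z$. For $z\in X^{\st}$, the set
$$Z_z=\{x\in\mc B:\phi_z(x)\le1+\min\phi_z\}$$
is non-empty, compact and convex. We denote its circumcentre by $r(z)$.

\begin{prop}\label{prop:r}
The set $X^{\st}$ is open, the map $r:X^{\st}\to\mc B$ is continuous and $G(k)$-equivariant, and $r\circ\vt_X$ is the identity of $\mc B$.
\end{prop}

\begin{proof}
Equivariance follows from Proposition \ref{prop:phi}. We prove continuity of $z\mapsto Z_z$, then of the circumcentre, and finally compute $r\circ\vt_X$.

\textit{Step 1:} Let $z_0\in X^{\st}$. Choose $\rho>0$ such that $\phi_{z_0}\ge3$ on the sphere of radius $\rho$ around $o$. Let $0<\varepsilon<1$. For $z$ in a neighbourhood of $z_0$, we have $|\phi_z-\phi_{z_0}|\le\varepsilon$ on the closed ball $B$ of radius $\rho$ around $o$. Since $\phi_z(o)=0$, convexity gives $\phi_z(x)\ge2d(o,x)/\rho$ outside $B$. Thus $z$ is stable, $Z_z\subset B$, and the minima of $\phi_z$ and $\phi_{z_0}$ differ by at most $\varepsilon$.

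If $x\in Z_z$, then $\phi_{z_0}(x)\le\min\phi_{z_0}+1+2\varepsilon$. Move $x$ towards a minimiser of $\phi_{z_0}$ by the fraction $2\varepsilon/(1+2\varepsilon)$ of their distance. By convexity, we reach a point of $Z_{z_0}$, and we have moved by at most $4\varepsilon\rho$. The same argument applies with $z$ and $z_0$ exchanged. The Hausdorff distance between $Z_z$ and $Z_{z_0}$ is therefore at most $4\varepsilon\rho$.

\textit{Step 2:} Let $Z$ and $Z'$ be at Hausdorff distance at most $\delta$, with circumcentres $c$ and $c'$, and let $R$ be the circumradius of $Z$. Then $Z$ lies in the ball of radius $R+2\delta$ around $c'$. The CAT(0) inequality at the midpoint of $[c,c']$ and the minimality of $R$ give
$$R^2\le\tfrac12R^2+\tfrac12(R+2\delta)^2-\tfrac14d(c,c')^2.$$
Hence $d(c,c')^2\le8\delta(R+\delta)$. Together with Step 1, this proves that $r$ is continuous.

\textit{Step 3:} Let $y\in A(S)$ and $z=\vt_X(y)$. By Proposition \ref{prop:cone}, we have $Z_z=G(k)_y\cdot(y+\Pi)$, where $\Pi=\{u\in X_*(S)_\RR:N(u)\le1\}$ is compact. Let $u\in\Pi$ have maximal length $R$. Then $Z_z$ lies in the ball of radius $R$ around $y$.

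The relative Weyl group $W_k$ acts on $X_*(S)$ through elements of $W$, so it preserves $\Pi$. As $G$ is semisimple, the orbit $W_ku$ has sum zero. Let $c\in\mc B$, and let $y+u'$ be its projection to the convex set $A(S)$. The projection does not increase distances, so
$$\max_{w\in W_k}d(c,y+wu)^2\ge\frac1{|W_k|}\sum_{w\in W_k}|u'-wu|^2=|u'|^2+R^2\ge R^2.$$
No ball of radius less than $R$ contains $Z_z$. Hence $r(z)=y$.
\end{proof}

\begin{thm}\label{thm:retraction}
Let $D\subset X^{\an}$ be universally dense and $G(k)$-stable. Then $\vt_X$ is a closed embedding of $\mc B$ in $D\cap X^{\st}$. The map
$$H(z,t)=h(r(z),t,z)$$
is a $G(k)$-equivariant strong deformation retraction of $D\cap X^{\st}$ onto $\vt_X(\mc B)$.
\end{thm}

\begin{proof}
The map $H$ is continuous and equivariant by Propositions \ref{prop:h} and \ref{prop:r}. For $t>0$, the point $H(z,t)$ lies in $D$ by Theorem \ref{thm:contraction}. It is Zariski-generic by Lemma \ref{lem:interior}, hence stable by Proposition \ref{prop:cone}. We have $H(z,0)=z$ and $H(z,1)=\vt_X(r(z))$. For $y\in\mc B$, we have $H(\vt_X(y),t)=h(y,t,\vt_X(y))=\vt_X(y)$. Finally, $\vt_X$ is a continuous section of a continuous map from a Hausdorff space, hence a closed embedding.
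\end{proof}

\begin{rmk}
The proof applies with any continuous equivariant left inverse of $\vt_X$ on $D\cap X^{\st}$ in place of $r$. Every equivariant retraction onto the building is thus the end of an equivariant strong deformation retraction.
\end{rmk}

\subsection{Strictly semistable points}

It remains to decide whether $X^{\st}=X^{\sst}$. Fix a maximal split torus $S$, a minimal parabolic $k$-subgroup $Q_0\supset S$, and a maximal torus $T\supset S_\Omega$. Let $\omega_1,\dots,\omega_\ell$ be the basis of $X_*(S)_\QQ$ dual to the simple relative roots.

\begin{lem}\label{lem:ss=s}
If $\langle w\chi,\omega_i\rangle\ne0$ for all $w\in W$ and all $i$, then $X^{\sst}=X^{\st}$.
\end{lem}

\begin{proof}
Let $z$ be semistable and $\lambda$ a nontrivial cocharacter over $k$. After conjugating by $G(k)$, we may assume that $\lambda=\sum_ic_i\omega_i$ with all $c_i\ge0$. Choose a Borel subgroup of $G_\Omega$ between $T$ and $(Q_0)_\Omega$. By the Bruhat decomposition, $z$ has above it a vector $uv'$, where $u$ lies in the unipotent radical of this Borel subgroup and $v'$ has weight $w\chi$ for some $w$. The difference $uv'-v'$ only involves weights obtained by adding positive roots to $w\chi$. So $m(z,\lambda')=-\langle w\chi,\lambda'\rangle$ for every dominant $\lambda'\in X_*(S)$. The numbers $-\langle w\chi,\omega_i\rangle$ are non-negative by semistability and nonzero by assumption. Hence $m(z,\lambda)>0$.
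\end{proof}

Now suppose that $\langle w\chi,\omega_i\rangle=0$. Let $\lambda\in X_*(S)$ be a positive multiple of $\omega_i$. Let $M$ be its centraliser, a Levi factor of the maximal parabolic subgroup $P_\lambda=M\ltimes U_\lambda$. Let $X_M\subset X_\Omega$ be the $M_\Omega$-orbit of the $T$-fixed line of weight $w\chi$. It is a flag variety of $M_\Omega$, and $\lambda$ acts trivially on all vectors above it.

\begin{lem}\label{lem:levi}
Every Zariski-generic point $z$ of $X_M^{\an}$ is semistable.
\end{lem}

\begin{proof}
Let $v$ lie above $z$, and let $\lambda'$ be a cocharacter of $G$ over $k$. We reduce to the case where $\lambda'$ takes its values in $S$, which we treat by averaging.

\textit{Step 1:} The number $m(z,\lambda')$ is unchanged when $\lambda'$ is conjugated by $P_{\lambda'}(k)$, since this group preserves the weight filtration of $\lambda'$ on $V$. The groups $P_\lambda$ and $P_{\lambda'}$ contain a common maximal split torus \cite[\S4]{BoT}. By conjugacy of maximal split tori in each of them, we may assume that $\lambda'=u\lambda''u^{-1}$, with $u\in U_\lambda(k)$ and $\lambda''$ a cocharacter of $M$.

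The vector $v$ has $\lambda$-weight zero, and $u^{-1}v-v$ only involves positive $\lambda$-weights. As $\lambda''$ commutes with $\lambda$, every $\lambda''$-weight occurring in $v$ occurs in $u^{-1}v$. Thus
$$m(z,\lambda')=m(u^{-1}z,\lambda'')\ge m(z,\lambda'').$$

\textit{Step 2:} The group $M(k)$ preserves the set of Zariski-generic points of $X_M^{\an}$, so we may assume that $\lambda''\in X_*(S)$. For $w'$ in the Weyl group $W_M$ of $M_\Omega$, the variety $X_M$ contains the $T$-fixed line of weight $w'w\chi$. Since $z$ is Zariski-generic, $v_{w'w\chi}\ne0$. Hence $m(z,\lambda'')\ge-\langle\bar\chi,\lambda''\rangle$, where $\bar\chi$ is the average of $W_Mw\chi$. Now $\bar\chi$ vanishes on the cocharacters of $T\cap M^{\der}$, and $\langle\bar\chi,\lambda\rangle=\langle w\chi,\lambda\rangle=0$. As
$$X_*(S)_\QQ=\QQ\lambda\oplus X_*(S\cap M^{\der})_\QQ,$$
we get $\langle\bar\chi,\lambda''\rangle=0$.
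\end{proof}

\begin{lem}\label{lem:obstruction}
If a $G(k)$-stable subset $D\subset X^{\an}$ meets $\pr_\Omega(X_M^{\an})$, then no map $D\to\mc B$ commutes with the action of $\lambda(k^\times)$.
\end{lem}

\begin{proof}
For a uniformiser $\varpi$ of $k$, the element $\lambda(\varpi)$ fixes $X_M^{\an}$ pointwise. It translates $A(S)$ by a nonzero vector, so its orbits in $\mc B$ are unbounded and it has no fixed point there.
\end{proof}

\section{Application to period domains}\label{sect:period}

We return to the notation of the introduction. Thus $k=\QQ_p$, the group $G$ is reductive, and $X$ is the flag variety of $(G,\mu)$ over $K$, so that $\mc F=X^{\an}$.

\subsection{Contractibility}

The one deep input is the following theorem.

\begin{thm}[{Gleason-Louren\c co \cite[Theorems 1.1 and 3.1]{GL}}]\label{thm:GL}
Let $(G,\mu,b)$ be a local Shimura datum and $C$ a complete algebraically closed extension of $\breve E$. The admissible locus is dense in the flag variety over $C$.
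\end{thm}

In \cite{GL} this is stated for the associated diamonds, whose topological spaces are those of the adic spaces. The adic flag variety maps continuously onto the Berkovich one, and the adic admissible locus is the preimage of $\Fa$. Admissibility is tested on geometric points. Theorem \ref{thm:GL} therefore shows that $\Fa$ is universally dense.

\begin{proof}[Proof of Theorem \ref{thmA}]
The variety $X$ is a flag variety of the semisimple group $G^{\ad}$, and we apply Section \ref{sect:dense} to this group. Assertion 2 follows from Theorems \ref{thm:GL} and \ref{thm:contraction}.

For assertion 1, fix a faithful representation of $G$ and let $I$ be the isocrystal it defines together with $b$. A point of $X$ gives a filtration of $I$. It is weakly admissible if $t_H(I)=t_N(I)$ and $t_H(I')\le t_N(I')$ for every sub-isocrystal $I'$, where $t_H$ and $t_N$ are the Hodge and Newton numbers \cite[Definition 1.18]{RZ}. The equality does not depend on the point. Each inequality defines a Zariski-open subset of $X$. If $\Fwa$ is non-empty, all these open subsets are non-empty, so $\Fwa$ contains every Zariski-generic point. We conclude by Corollary \ref{cor:generic}.
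\end{proof}

\subsection{The basic case}

Let $b$ be basic. Then $J$ and $G$ become isomorphic over $\breve\QQ_p$, so $X$ is a flag variety of $J^{\ad}_K$. The inner product turns $\mu$ into a rational character, a suitable multiple of which defines a very ample linearised line bundle $L$ on $X$. The $T$-fixed points of $X$ correspond to the cocharacters $w\mu$. There is a constant $c\ne0$ such that the line corresponding to $w\mu$ has weight $c\,(w\mu,\cdot)$. We apply Section \ref{sect:retraction} to $(J^{\ad},X,L)$, and use three known facts.

\begin{enumerate}
\item[(F1)] If $\Fwa$ is non-empty, it equals $X^{\sst}$ (Totaro \cite[Theorem 3]{Tot}, see also \cite[Theorem 9.7.3]{DOR}).
\item[(F2)] Let $H$ be a connected reductive $\QQ_p$-group and $\mu'$ a minuscule cocharacter. Each geometric point $z$ of the flag variety of $(H,\mu')$ defines a modification $\mc E_z$ of the trivial $H$-bundle on the Fargues-Fontaine curve, compatibly with inclusions of Levi subgroups. A bundle is semistable if and only if its slope cocharacter is central. There exists $z$ such that $\mc E_z$ is semistable. Its slope is then, up to sign, the image of $\mu'$ in
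$$\pi_1(H)_{\Gal}\otimes\QQ\simeq X_*(Z(H))^{\Gal}_\QQ.$$
See \cite[\S\S1, 2.2 and 5.2]{CFS} and \cite{Rap}.
\item[(F3)] For a basic local Shimura datum, $\Fa$ is the locus where the $J^{\ad}$-bundle $\mc E_z$ is semistable \cite[\S\S3 and 5.1]{CFS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmB}]
As seen above, $D$ is universally dense. By (F1) and (F3), it is stable under $J^{\ad}(\QQ_p)$ and contained in $X^{\sst}$. The set $X^{\st}$ is open by Proposition \ref{prop:r}, and dense by Proposition \ref{prop:cone} and Corollary \ref{cor:generic}. So $D^{\st}=D\cap X^{\st}$ is open and dense in $D$. Assertion 1 is Theorem \ref{thm:retraction}.

In assertion 2, the implication (a) $\Rightarrow$ (b) is Lemma \ref{lem:ss=s}. The implications (b) $\Rightarrow$ (c) $\Rightarrow$ (d) follow from assertion 1. We prove that (d) fails if $(w\mu,\omega_i)=0$ for some $w$ and $i$. Choose a positive multiple $\lambda$ of $\omega_i$ that lifts to a cocharacter of $J$. Let $M\subset J^{\ad}$ be its centraliser, and let $X_M$ be the flag variety of $(M,w\mu)$. By Lemma \ref{lem:obstruction}, it is enough to find a point of $X_M^{\an}$ that projects into $D$.

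If $D=\Fwa$, such a point is given by Lemma \ref{lem:levi} and (F1).

If $D=\Fa$, use (F2) to choose a geometric point $z$ of $X_M$ whose $M$-bundle is semistable. We have $X_*(Z(M))_\QQ^{\Gal}=\QQ\lambda$. The kernel of $X_*(T)_\QQ\to\pi_1(M)_{\Gal}\otimes\QQ$ is spanned by the coroots of $M$ and by the differences of Galois-conjugate cocharacters, all of which are orthogonal to $\lambda$. The slope of the $M$-bundle is therefore, up to sign, the orthogonal projection of $w\mu$ to $\QQ\lambda$. This projection is zero. The induced $J^{\ad}$-bundle has slope zero as well, hence is semistable, and $z$ is admissible by (F3).
\end{proof}

\begin{cor}
Under the assumptions of Theorem \ref{thmB}, let $\Gamma\subset J^{\ad}(\QQ_p)$ be discrete and torsion-free. Then $\Gamma\backslash D^{\st}$ retracts by deformation onto $\Gamma\backslash\mc B$. It is an aspherical space with fundamental group $\Gamma$.
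\end{cor}

\begin{proof}
The group $\Gamma$ acts freely and properly discontinuously on $\mc B$. It does so on the contractible space $D^{\st}$ too, because $r$ is continuous and equivariant. The homotopy of Theorem \ref{thm:retraction} passes to the quotient.
\end{proof}

\subsection{Examples}\label{sect:examples}

We conclude by making condition (a) of Theorem \ref{thmB} explicit in three situations.

\begin{ex}
Let $J^{\ad}$ be the Weil restriction to $\QQ_p$ of $\PGL_m(\Delta)$, where $\Delta$ is a central division algebra of index $e$ over a finite extension $k'$ of $\QQ_p$. Put $n=me$. Let $\mu$ have components $(1^{d_\tau},0^{n-d_\tau})$, indexed by the embeddings $\tau$ of $k'$. For $0<i<m$, all components of $\omega_i$ are $(1^{ie},0^{n-ie})$. Up to a positive factor, the values of $(w\mu,\omega_i)$ are
$$\sum_\tau\Big(j_\tau-\frac{id_\tau}{m}\Big),\qquad j_\tau\in\ZZ,\quad\max(0,d_\tau+ie-n)\le j_\tau\le\min(d_\tau,ie).$$
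The interval allowed for $j_\tau$ contains $id_\tau/m$. So the value zero occurs exactly when $m$ divides $i\sum_\tau d_\tau$. Condition (a) thus holds if and only if $\sum_\tau d_\tau$ is prime to $m$. For instance, the period domains in the Grassmannian of planes with $J^{\ad}=\PGL_4$ are contractible, but have no equivariant map to the building.
\end{ex}

\begin{ex}
Let $J^{\ad}$ be split and simple, not of type $A$, and let $\mu$ be minuscule. The highest root and the highest short root are proportional to fundamental weights. Every coroot is therefore $W$-conjugate to a multiple of some $\omega_i$. As the rank is at least $2$, the cocharacter $\mu$ is orthogonal to some coroot, and condition (a) fails. Together with the previous example, this shows that the case treated in \cite{SZ} is the only one, among split simple groups with minuscule $\mu$, in which the whole period domain retracts equivariantly onto the building.
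\end{ex}

\begin{ex}
Let $G$ be any adjoint group and $b=1$, so that $J=G$. Condition (a) holds for all $\mu$ outside finitely many hyperplanes of $X_*(T)_\QQ$. For such $\mu$, the locus $\Fwa$ is non-empty \cite[Proposition 2.2]{CFS}. The building of every adjoint group over $\QQ_p$ is thus an equivariant strong deformation retract of a period domain.
\end{ex}

\begin{thebibliography}{RTW10}

\bibitem[Ber90]{Ber90} V. G. Berkovich, \textit{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber95]{Ber95} V. G. Berkovich, The automorphism group of the Drinfeld half-plane, \textit{C. R. Acad. Sci. Paris S\'er. I} 321 (1995).

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BoT65]{BoT} A. Borel and J. Tits, Groupes r\'eductifs, \textit{Publ. Math. IH\'ES} 27 (1965).

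\bibitem[BT72]{BT1} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local I, \textit{Publ. Math. IH\'ES} 41 (1972).

\bibitem[BT84]{BT2} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local II, \textit{Publ. Math. IH\'ES} 60 (1984).

\bibitem[Bur92]{Bur} J.-F. Burnol, Remarques sur la stabilit\'e en arithm\'etique, \textit{Int. Math. Res. Not.} (1992).

\bibitem[CFS21]{CFS} M. Chen, L. Fargues and X. Shen, On the structure of some $p$-adic period domains, \textit{Camb. J. Math.} 9 (2021). arXiv:1710.06935.

\bibitem[Cha22]{Cha} D. Chanfi, Polyhedral compactifications of Bruhat-Tits buildings of quasi-reductive groups, arXiv preprint, June 2022.

\bibitem[DOR10]{DOR} J.-F. Dat, S. Orlik and M. Rapoport, \textit{Period domains over finite and $p$-adic fields}, Cambridge Tracts in Math. 183, 2010.

\bibitem[GL22]{GL} I. Gleason and J. Louren\c co, On the connectedness of $p$-adic period domains. arXiv:2210.08625.

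\bibitem[Har13]{Har} U. Hartl, On a conjecture of Rapoport and Zink, \textit{Invent. Math.} 193 (2013).

\bibitem[Jan03]{Jan} J. C. Jantzen, \textit{Representations of algebraic groups}, 2nd edition, Amer. Math. Soc., 2003.

\bibitem[May22]{May} A. Mayeux, Bruhat-Tits theory from Berkovich's point of view. Analytic filtrations, \textit{Ann. H. Lebesgue} 5 (2022).

\bibitem[Mie26]{Mie} Y. Mieda, On Siegel domains in $p$-adic period spaces. arXiv:2611.40359.

\bibitem[PV92]{PV} M. van der Put and H. Voskuil, Symmetric spaces associated to split algebraic groups over a local field, \textit{J. Reine Angew. Math.} 433 (1992).

\bibitem[Rap18]{Rap} M. Rapoport, Accessible and weakly accessible period domains, appendix to P. Scholze, On the $p$-adic cohomology of the Lubin-Tate tower, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[Rou77]{Rou} G. Rousseau, \textit{Immeubles des groupes r\'eductifs sur les corps locaux}, th\`ese, Orsay, 1977.

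\bibitem[RTW10]{RTW} B. R\'emy, A. Thuillier and A. Werner, Bruhat-Tits theory from Berkovich's point of view I. Realizations and compactifications of buildings, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem[RZ96]{RZ} M. Rapoport and Th. Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.

\bibitem[Shr26]{Shr} V. Shram, Cocompactness in $p$-adic period domains. arXiv:2611.40733.

\bibitem[SZ25]{SZ} X. Shen and R. Zhao, Bruhat-Tits buildings and $p$-adic period domains. arXiv:2502.13468.

\bibitem[Tot96]{Tot} B. Totaro, Tensor products in $p$-adic Hodge theory, \textit{Duke Math. J.} 83 (1996).

\bibitem[Vos00]{Vos} H. Voskuil, Non-archimedean flag domains and semistability I. arXiv:math/0011274.

\end{thebibliography}

\end{document}
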